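\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Fixed subgroups of automorphisms of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\it fixed subgroup} of an automorphism of a group consists of the
elements which the automorphism does not move. We prove that the fixed
subgroup of any automorphism of any finitely generated Coxeter group is
finitely generated and undistorted. It is moreover finitely presented,
bicombable, and virtually of type $F$. Finite generation was known for
Coxeter groups having no irreducible affine parabolic subgroup of rank at
least 3. The main step is a rigidity theorem: up to a bounded error, meets
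in the weak order do not depend on the Coxeter generating set. Periodic
subgroups and finite extensions are treated in the last section.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set. A group $W$ is a {\it Coxeter group} with {\it
Coxeter generating set} $S$ if it has a presentation
$$W = \langle S \ | \ (st)^{m_{st}} \ {\rm whenever} \ m_{st} < \infty
\rangle,$$
in which $m_{ss}=1$ and $m_{st}=m_{ts} \in \{2,3,\dots,\infty\}$ for $s \neq
t$. The pair $(W,S)$ is then a {\it Coxeter system}, or simply a {\it
system}. For $T \subseteq S$ we write $W_T = \langle T \rangle$. The
conjugates of the subgroups $W_T$ are the {\it parabolic subgroups} of $W$.

Let $\ell$ denote word length with respect to $S$, and put
$d(x,y)=\ell(x^{-1}y)$. The {\it interval} between $x$ and $y$ is
$$I(x,y) = \{ z \in W \ | \ d(x,z)+d(z,y)=d(x,y) \}.$$
The elements of $I(1,y)$ are the {\it prefixes} of $y$, and the prefix
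relation is the {\it weak order} on $W$. Every nonempty subset of $W$ has a
greatest lower bound in this order (Theorem~3.2.1 of \cite{BjBr}). After a
translation, this says that for any $o \in W$ and any nonempty $A \subseteq
W$ there is a unique element $m_o(A)$ satisfying
\begin{equation} \label{meetdef}
\bigcap_{a \in A} I(o,a) = I(o,m_o(A)).
\end{equation}
We call $m_o(A)$ the {\it meet} of $A$ based at $o$.

Meets depend on $S$, and not only on $W$. For example, let $W = \langle
a,b,c \ | \ a^2,b^2,c^2 \rangle$. The meet of $\{ab,c\}$ based at $1$ is
trivial if we use $S=\{a,b,c\}$, and is equal to $a$ if we use
$S'=\{a,b,aca\}$.

Given a set $\Phi$ of automorphisms of a group $G$, let
$$\Fix(\Phi) = \{ g \in G \ | \ \varphi(g)=g \ {\rm for \ all} \ \varphi \in
\Phi \}.$$
The first question to ask about this subgroup is whether it is finitely
generated. For a single automorphism of a finitely generated free group this
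was conjectured by Scott and proved by Gersten \cite{Ge}. (See also
\cite{Co}, and \cite{BeHa} for the sharp bound on the rank.) The answer is
also positive for hyperbolic groups (\cite{Pa}, \cite{Ne}). It is negative
for $F_2 \times {\mathbb Z} = \langle a,b \rangle \times \langle t \rangle$,
as one sees from the automorphism $a \mapsto at$, $b \mapsto b$, $t \mapsto
t$. Since $F_2 \times {\mathbb Z}$ has index 4 in a Coxeter group, a positive
answer for Coxeter groups cannot be inherited from a general statement about
their subgroups of finite index.

Several cases of the question for Coxeter groups have been settled. If
$\Phi$ preserves $S$, then $\Fix(\Phi)$ is again a finitely generated Coxeter
group (\cite{He}, \cite{Mu}). Fioravanti \cite{Fi1} proved that the fixed
subgroup of any automorphism of a right-angled Coxeter group is finitely
generated, undistorted and cocompactly cubulated. Fioravanti, Levcovitz and
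Sageev \cite{FLS} extended this to the systems having no irreducible affine
parabolic subgroup of rank at least 3. In both papers one shows that
automorphisms preserve a coarse median on $W$. This method does not apply
to $W$ in general: by work of Cashen, Chu and Tao \cite{CCT}, a parabolic
subgroup of type $\tilde{A}_2$, for instance, prevents $W$ from having any
coarsely equivariant coarse median.

In this paper we answer the question for every system. A few more terms are
needed for the statement. A finitely generated subgroup is {\it undistorted}
if its inclusion is a quasi-isometric embedding. A group is {\it of type
$VF$} if some subgroup of finite index has a finite classifying space.
Finally, let $G$ have a finite symmetric generating set $X$, with word length
$|\cdot|$ and word metric $\rho$. We call $G$ {\it bicombable} if there are
a constant $\kappa$ and sequences $\sigma_g(0),\sigma_g(1),\dots$ in $G$,
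one for each $g \in G$, such that

\vskip 2mm

\noindent 1. \ $\sigma_g(0)=1$, $\sigma_g(t)=g$ for $t \geq |g|$, and
$\rho(\sigma_g(t),\sigma_g(t+1)) \leq \kappa$ for all $t$, and

\vskip 2mm

\noindent 2. \ $\rho(a\sigma_g(t),\sigma_{agb}(t)) \leq \kappa$ for all $t$
and all $a,b \in X \cup \{1\}$.

\vskip 2mm

\noindent (Thus our combings are synchronous and have linear length. We do
not ask that they be parametrized as quasi-geodesics.)

\begin{theorem} \label{main}
Let $(W,S)$ be a Coxeter system and let $\Phi$ be a finite set of
automorphisms of $W$. Then $\Fix(\Phi)$ is finitely generated and
undistorted in $W$. It is bicombable, finitely presented and of type $VF$,
it satisfies a quadratic isoperimetric inequality, and its conjugacy problem
is solvable. The same conclusions hold for $\Fix(\Phi) \cap P$, where $P$ is
any parabolic subgroup.
\end{theorem}

The automorphisms in $\Phi$ need not preserve $P$, nor even the set of
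reflections. We will deduce Theorem~\ref{main} from the following rigidity
property of the weak order.

\begin{theorem} \label{rigid}
Let $(W,S)$ and $(W,S')$ be two Coxeter systems for the same group, with
meets $m$ and $m'$. There is a constant $Q$ such that
$$d(m_o(A),m'_o(A)) \leq Q$$
for every $o \in W$ and every nonempty subset $A \subseteq W$, finite or
infinite.
\end{theorem}

A further result (Theorem~\ref{last}), on periodic subgroups and on finite
extensions of $W$, is stated and proved in Section~6. We do not obtain an
analogue of the Bestvina--Handel bound: the number of generators which we
find for $\Fix(\Phi)$ depends on $\Phi$.

Two of our arguments have close precedents. The idea of recognizing the
walls of one system from within another by means of elements of finite order
is used in \cite{FLS}. The descent by which we obtain finite generation is a
version of the arguments of Cooper \cite{Co}, Paulin \cite{Pa} and Fioravanti
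\cite{Fi1}, in which meets of infinite sets take the place of medians. We
make no use of the description of all Coxeter generating sets of $W$, which
was recently completed in \cite{Fi2}.

\section{Halfspaces and involutions}

Here is an outline of the proof. A reflection of one system for $W$ need not
be a reflection of another, but it is still an involution. We show that if
an involution moves both ends of a geodesic a bounded distance, then it moves
the whole geodesic a bounded distance. It follows that a geodesic of one
system cannot cross a wall of the other, travel far from it, and return.
Since intervals are intersections of halfspaces, this lets us compare first
the intervals and then the meets of the two systems. Finally, the meet of a
set of fixed elements turns out to be almost fixed, and finitely many such
meets suffice to shorten every long fixed element.

We first fix notation for a system $(W,S)$; the facts recalled here can be
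found in Chapters 5 and 6 of \cite{Hu}. Let $V$ be the geometric
representation of $W$, with basis $\{\alpha_s \ | \ s \in S\}$ and its
invariant bilinear form. The {\it roots} are the vectors $w\alpha_s$. The
coefficients of a root $\beta$ are either all nonnegative ($\beta>0$) or all
nonpositive ($\beta<0$), and $\ell(w)$ is the number of roots $\beta>0$ with
$w\beta<0$. Write $r_\beta$ for the reflection in $\beta$.

The {\it height} $\hgt(v)$ of a vector $v \in V$ is the sum of its
coefficients. For any $M$, only finitely many roots satisfy $|\hgt(\beta)|
\leq M$. Indeed, these roots form a bounded set, so the corresponding
reflections lie in a compact subset of ${\rm GL}(V)$, and $W$ is a discrete
subgroup of ${\rm GL}(V)$.

The {\it halfspace} associated to a root $\beta$ is
$$C_\beta = \{ w \in W \ | \ w^{-1}\beta<0 \}.$$
Its complement is $C_{-\beta}$. We have $wC_\beta=C_{w\beta}$, and $1 \not\in
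C_\beta$ exactly when $\beta>0$. The number of halfspaces which contain $y$
but not $x$ is $d(x,y)$. Consequently $I(x,y)$ is the intersection of all
halfspaces containing both $x$ and $y$. The unique halfspace containing $w$
but not $ws$ is $C_{-w\alpha_s}$, and the corresponding reflection exchanges
$w$ and $ws$.

The distance to a halfspace can be read off from its reflection:
\begin{equation} \label{displace}
d(x,C_\beta) \leq d(x,r_\beta x) \leq 2d(x,C_\beta) \quad {\rm whenever} \ x
\not\in C_\beta.
\end{equation}
The first inequality holds because $r_\beta x \in C_\beta$. For the second,
take a shortest path from $x$ to $C_\beta$. If it ends at $c$, then its
penultimate vertex is $r_\beta c$, and so $d(c,r_\beta x) = d(r_\beta c,x) <
d(x,c)$.

We need two results from the literature. A positive root $\beta$ {\it
dominates} a positive root $\gamma$ if $C_\beta \subseteq C_\gamma$. The
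first result is due to Fu \cite{Fu}, and extends the finiteness theorem of
Brink and Howlett \cite{BrHo}.

\begin{theorem} \label{fu}
For each $n$, only finitely many positive roots dominate at most $n$ positive
roots.
\end{theorem}

The second is due to Deodhar \cite{De}; see also Richardson \cite{Ri}.

\begin{theorem} \label{deodhar}
Every involution in $W$ can be written $r_{\beta_1} \cdots r_{\beta_k}$,
where the roots $\beta_1,\dots,\beta_k$ are pairwise orthogonal. (In
particular $k \leq |S|$.)
\end{theorem}

Our first lemma says that neighborhoods of halfspaces are nearly convex.

\begin{lemma} \label{convex}
For each $n$ there is a number $L(n)$ with the following property. If $C$ is
a halfspace, $d(x,C) \leq n$, $d(y,C) \leq n$, and $z \in I(x,y)$, then
$d(z,C) \leq L(n)$.
\end{lemma}

\begin{proof}
Translating, we may assume that $z=1$. We may also assume that $1 \not\in
C$, so that $C=C_\beta$ with $\beta>0$. Let $\gamma$ be a positive root
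dominated by $\beta$. Since $C_\gamma$ does not contain $1 \in I(x,y)$, it
omits $x$ or $y$. Fix $c \in C$ with $d(x,c) \leq n$. Every such $C_\gamma$
contains $c$, so at most $n$ of them omit $x$. In the same way at most $n$
of them omit $y$. Thus $\beta$ dominates at most $2n$ positive roots. By
Theorem~\ref{fu} there are finitely many such $\beta$, and we let $L(n)$ be
an upper bound for the distances $d(1,C_\beta)$.
\end{proof}

\begin{lemma} \label{involution}
Let $u \in W$ be an involution. If $d(x,ux) \leq n$, $d(y,uy) \leq n$, and
$z \in I(x,y)$, then $d(z,uz) \leq 2|S|L(n)$.
\end{lemma}

\begin{proof}
Write $u=r_{\beta_1} \cdots r_{\beta_k}$ as in Theorem~\ref{deodhar}. Then
$u\beta_i=-\beta_i$, so $u$ exchanges $C_{\beta_i}$ and $C_{-\beta_i}$. Each
of these two halfspaces therefore contains one of $x,ux$ and one of $y,uy$.
By Lemma~\ref{convex}, both halfspaces lie within $L(n)$ of $z$. Applying
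(\ref{displace}) to the one which does not contain $z$, we obtain
$d(z,r_{\beta_i}z) \leq 2L(n)$. As $W$ acts on itself by isometries,
$$d(z,uz) \leq \sum_{i=1}^k d(z,r_{\beta_i}z) \leq 2|S|L(n),$$
as claimed.
\end{proof}

We must also be able to pass from individual halfspaces to their
intersection. The next lemma is closely related to the finiteness of the
sets of low elements studied in \cite{DyHo} and \cite{DFHM}. We give a
direct proof.

\begin{lemma} \label{intersect}
For each $n$ there is a number $K(n)$ with the following property. Let
$\mathcal C$ be a family of halfspaces whose intersection $Y$ is nonempty.
If $d(x,C) \leq n$ for every $C \in {\mathcal C}$, then $d(x,Y) \leq K(n)$.
\end{lemma}

\begin{proof}
We may assume that $x=1$. Only finitely many positive roots $\beta$ satisfy
$d(1,C_\beta) \leq n$, because each element $w$ lies in $C_\beta$ for exactly
$\ell(w)$ positive roots. Let $M \geq 0$ be a bound for their heights, and
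put
$$Z = \{ y \in W \ | \ \hgt(y\alpha_s) \geq -M \ {\rm for \ all} \ s \in S
\}.$$
The set $Z$ does not depend on $\mathcal C$. It is enough to show that $Z$
meets $Y$ and that $Z$ is finite.

Let $y$ be an element of $Y$ of least length, and let $s \in S$. If
$y\alpha_s>0$, then certainly $\hgt(y\alpha_s) \geq -M$. If $y\alpha_s<0$,
then $\ell(ys)<\ell(y)$, so $ys \not\in Y$. Some member of $\mathcal C$
therefore contains $y$ but not $ys$, and this member must be
$C_{-y\alpha_s}$. It lies within $n$ of $1$, so $\hgt(-y\alpha_s) \leq M$.
Hence $y \in Z$.

Suppose now that $Z$ contains a sequence $y_1,y_2,\dots$ of strictly
increasing length. The heights of roots which are at least $-M$ form a
well-ordered set, since only finitely many lie below any given bound.
Passing to a subsequence once for each $s \in S$, we may thus assume that
$\hgt(y_1\alpha_s) \leq \hgt(y_2\alpha_s)$ for all $s$. By linearity,
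$\hgt(y_1\gamma) \leq \hgt(y_2\gamma)$ for every positive root $\gamma$. In
particular $y_2\gamma<0$ implies $y_1\gamma<0$. This gives $\ell(y_2) \leq
\ell(y_1)$, a contradiction.
\end{proof}

Lemma~\ref{intersect} will be used in the following form.

\begin{lemma} \label{nearmeet}
Let $o,x \in W$ and let $A \subseteq W$ be nonempty. Suppose that $x$ lies
within $n$ of every halfspace which contains $o$ and meets $A$. Then $x$
lies within $K(n)$ of $I(o,m_o(A))$.
\end{lemma}

\begin{proof}
The intersection of the halfspaces in question is $\bigcap_{a \in A} I(o,a)$.
Now apply (\ref{meetdef}) and Lemma~\ref{intersect}.
\end{proof}

Finally, we record an elementary estimate:
\begin{equation} \label{squeeze}
{\rm if} \ d(x,I(o,y)) \leq p \ {\rm and} \ d(o,y) \leq d(o,x)+q, \ {\rm
then} \ d(x,y) \leq 2p+q.
\end{equation}
To see this, choose $z \in I(o,y)$ with $d(x,z) \leq p$, and note that
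$d(z,y) = d(o,y)-d(o,z) \leq p+q$.

\section{Comparing two systems}

Throughout this section $(W,S)$ and $(W,S')$ are two systems for the same
group. Primes indicate objects defined by means of $S'$, so that we have
$d'$, $I'$, $m'$ and $K'$. Fix an integer $\lambda$ such that $d \leq
\lambda d'$ and $d' \leq \lambda d$.

\begin{proposition} \label{compare}
There is a constant $D$ such that, whenever $C'$ is a halfspace of $(W,S')$,
$x,y \in C'$, and $z \in I(x,y)$, we have $d'(z,C') \leq D$.
\end{proposition}

\begin{proof}
We may assume that $z \not\in C'$. Let $u$ be the reflection of $(W,S')$
which exchanges $C'$ with its complement. Choose a geodesic from $x$ to $y$
in the Cayley graph of $(W,S)$ which passes through $z$. Let $x_1$ be its
last vertex in $C'$ before $z$, and let $y_1$ be its first vertex in $C'$
after $z$. Then $z \in I(x_1,y_1)$.

Each of $x_1$ and $y_1$ is at $d$-distance 1, and so at $d'$-distance at most
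$\lambda$, from the complement of $C'$. By (\ref{displace}) for the system
$(W,S')$, both $d'(x_1,ux_1)$ and $d'(y_1,uy_1)$ are at most $2\lambda$.
Hence both $d(x_1,ux_1)$ and $d(y_1,uy_1)$ are at most $2\lambda^2$.

We now regard $u$ merely as an involution, and apply Lemma~\ref{involution}
in the system $(W,S)$. Since $uz \in C'$, we obtain
$$d'(z,C') \leq d'(z,uz) \leq \lambda d(z,uz) \leq 2\lambda
|S|L(2\lambda^2).$$
The right-hand side is the required constant $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Enlarge $D$ so that Proposition~\ref{compare} also holds with the roles of
$S$ and $S'$ exchanged, and let $k = \max \{K(D),K'(D)\}$. Write $x=m_o(A)$
and $x'=m'_o(A)$.

We have $x \in I(o,a)$ for every $a \in A$. By Proposition~\ref{compare},
$x$ is at $d'$-distance at most $D$ from every halfspace of $(W,S')$ which
contains $o$ and meets $A$. Lemma~\ref{nearmeet} then gives
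\begin{equation} \label{half}
d'(x,I'(o,x')) \leq k.
\end{equation}
By symmetry there is an element $z \in I(o,x)$ with $d(x',z) \leq k$. Apply
Proposition~\ref{compare} and Lemma~\ref{nearmeet} once more, this time to
$z$ and the set $\{x\}$. We find that $d'(z,I'(o,x)) \leq k$, and therefore
$$d'(o,x') \leq d'(o,z) + \lambda k \leq d'(o,x) + (1+\lambda)k.$$
Together with (\ref{half}) and (\ref{squeeze}), this shows that $d'(x,x')
\leq (3+\lambda)k$. We may take $Q=\lambda(3+\lambda)k$.
\end{proof}

We restate the result in terms of automorphisms.

\begin{proposition} \label{auto}
For each $\varphi \in \Aut(W)$ there is a constant $Q_\varphi$ such that
$$d\bigl(\varphi(m_o(A)), \, m_{\varphi(o)}(\varphi(A))\bigr) \leq
Q_\varphi$$
for every $o \in W$ and every nonempty $A \subseteq W$.
\end{proposition}

\begin{proof}
Take $S'=\varphi^{-1}(S)$. Then $\varphi$ is an isometry from $(W,d')$ onto
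$(W,d)$, so it carries $m'_o(A)$ to $m_{\varphi(o)}(\varphi(A))$. The
distance in the statement is thus $d'(m_o(A),m'_o(A))$, which is at most
$\lambda Q$.
\end{proof}

\section{Generating the fixed subgroup}

We return to a single system $(W,S)$. Call a subgroup $H \leq W$ {\it
coarsely meet-closed} if there is an integer $R \geq 0$ such that
$d(m_1(A),H) \leq R$ for every nonempty $A \subseteq H$. Since $m_o(A) = o
\, m_1(o^{-1}A)$, the same bound then holds for meets based at any $o \in H$.

\begin{lemma} \label{closed}
Let $\Phi \subseteq \Aut(W)$ be finite and let $T \subseteq S$. Then $H =
\Fix(\Phi) \cap W_T$ is coarsely meet-closed.
\end{lemma}

\begin{proof}
For $x \in W_T$, consider the tuple $\delta(x) =
(x^{-1}\varphi(x))_{\varphi \in \Phi}$. Two elements $x,y \in W_T$ satisfy
$\delta(x)=\delta(y)$ if and only if $yx^{-1} \in H$.

Let $A \subseteq H$ be nonempty, and put $x=m_1(A)$. Every prefix of an
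element of $W_T$ lies in $W_T$, so $x \in W_T$. Each $\varphi \in \Phi$
fixes $1$ and $A$, and so Proposition~\ref{auto} gives
$\ell(x^{-1}\varphi(x)) \leq Q_\varphi$. Thus $\delta(x)$ takes only
finitely many values as $A$ varies. All of the meets $m_1(A)$ therefore lie
in a finite union of cosets $Hx_1 \cup \dots \cup Hx_j$, and we may take $R =
\max_i \ell(x_i)$.
\end{proof}

The next proof is the reason for allowing infinite sets $A$.

\begin{proposition} \label{generate}
A coarsely meet-closed subgroup $H \leq W$ is finitely generated and
undistorted.
\end{proposition}

\begin{proof}
For each $w \in W$ of length $2R+1$, let $A_w$ be the set of all elements of
$H$ which have $w$ as a prefix. If $A_w$ is nonempty, put $p_w=m_1(A_w)$ and
choose $h_w \in H$ with $d(h_w,p_w) \leq R$. Since $w$ is a common prefix of
the elements of $A_w$, it is a prefix of $p_w$, and so $\ell(p_w) \geq 2R+1$.
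Let $X$ be the finite set consisting of the elements $h_w^{\pm 1}$ and all
elements of $H$ of length at most $2R$.

We show by induction on $\ell(h)$ that each $h \in H$ is a product of at most
$\ell(h)$ elements of $X$; both assertions follow from this. There is
nothing to prove if $\ell(h) \leq 2R$. Otherwise $h$ lies in some $A_w$, and
$p_w$ is a prefix of $h$. Hence
$$\ell(h_w^{-1}h) \leq d(h_w,p_w)+d(p_w,h) \leq R + \ell(h) - (2R+1) <
\ell(h).$$
The inductive hypothesis applies to $h_w^{-1}h \in H$, and the claim follows
for $h$.
\end{proof}

\section{Combing with meets}

The remaining parts of Theorem~\ref{main} rest on the fact that meets are
stable under small perturbations, regardless of the size of the set involved.

\begin{lemma} \label{stable}
For each $n$ there is a number $J(n)$ with the following property. If
$d(o,\bar{o}) \leq n$, and if $A$ and $\bar{A}$ are nonempty subsets of $W$
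at Hausdorff distance at most $n$, then $d(m_o(A),m_{\bar{o}}(\bar{A})) \leq
J(n)$.
\end{lemma}

\begin{proof}
Write $x=m_o(A)$, $\bar{x}=m_{\bar{o}}(\bar{A})$ and $k=K(L(n))$. Let $C$ be
a halfspace which contains $\bar{o}$ and meets $\bar{A}$. Then $C$ lies
within $n$ of $o$ and within $n$ of some $a \in A$. As $x \in I(o,a)$,
Lemma~\ref{convex} gives $d(x,C) \leq L(n)$. By Lemma~\ref{nearmeet},
$d(x,I(\bar{o},\bar{x})) \leq k$. Symmetrically $d(\bar{x},I(o,x)) \leq k$,
so that
$$d(\bar{o},\bar{x}) \leq n + d(o,x) + k \leq d(\bar{o},x) + 2n + k.$$
By (\ref{squeeze}) we may take $J(n)=3k+2n$.
\end{proof}

Let $G$ be a finitely generated group with word metric $\rho$. A {\it coarse
meet} on $G$ assigns an element $\mu_o(A) \in G$ to each $o \in G$ and each
finite nonempty $A \subseteq G$, in such a way that for some constant $c$ the
following hold.

\vskip 2mm

\noindent (M1) \ $\rho(\mu_o(\{a\}),a) \leq c$, and $\rho(\mu_o(A),o) \leq c$
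whenever $o \in A$.

\vskip 2mm

\noindent (M2) \ $\rho(\mu_o(A),\mu_{\bar{o}}(\bar{A})) \leq c$ whenever
$\rho(o,\bar{o}) \leq 1$ and $A,\bar{A}$ are at Hausdorff distance at most 1.

\vskip 2mm

\noindent (M3) \ $\rho(g\mu_o(A),\mu_{go}(gA)) \leq c$ for all $g \in G$.

\vskip 2mm

We comb $G$ by taking meets of larger and larger balls. (For $G=W$, compare
the biautomatic structure which Osajda and Przytycki construct from the weak
order in \cite{OsPr}.)

\begin{proposition} \label{comb}
A finitely generated group with a coarse meet is bicombable.
\end{proposition}

\begin{proof}
Let $B(x,t)$ be the ball of radius $t$ about $x$ in $G$. Put
$\sigma_g(0)=1$, put $\sigma_g(t)=g$ for $t \geq |g|$, and put
$$\sigma_g(t) = \mu_g(B(1,t)) \quad {\rm for} \ 0<t<|g|.$$
By (M1), $\sigma_g(t)$ lies within $c$ of $\mu_g(B(1,t))$ for every $t \geq
0$. The balls $B(1,t)$ and $B(1,t+1)$ are at Hausdorff distance at most 1,
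so (M2) gives $\rho(\sigma_g(t),\sigma_g(t+1)) \leq 3c$.

Now let $|a|,|b| \leq 1$. The balls $B(a,t)$ and $B(1,t)$ are also at
Hausdorff distance at most 1, and $\rho(ag,agb) \leq 1$. Thus consecutive
terms in the list
$$a\sigma_g(t), \quad a\mu_g(B(1,t)), \quad \mu_{ag}(B(a,t)), \quad
\mu_{agb}(B(1,t)), \quad \sigma_{agb}(t)$$
are at distance at most $c$, by (M1), (M3), (M2) and (M1), respectively. We
may take $\kappa=4c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $W$ is itself parabolic, it suffices to consider $H=\Fix(\Phi) \cap P$.
After conjugating both $P$ and $\Phi$ by an inner automorphism, we may assume
that $P=W_T$. By Lemma~\ref{closed} and Proposition~\ref{generate}, $H$ is
coarsely meet-closed, finitely generated and undistorted.

For $o \in H$ and finite nonempty $A \subseteq H$, let $\mu_o(A)$ be any
element of $H$ within $R$ of $m_o(A)$. A word metric on $H$ is bi-Lipschitz
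equivalent to the restriction of $d$. Therefore (M1) and (M3) follow from
the corresponding exact identities for $m$, and (M2) follows from
Lemma~\ref{stable}. By Proposition~\ref{comb}, $H$ is bicombable.

The other conclusions are standard consequences of this. Joining $1$ to the
vertices of a based loop of length $n$ by combing paths divides that loop
into at most $n^2$ loops of bounded length. Hence $H$ is finitely presented
and satisfies a quadratic isoperimetric inequality.

Suppose that $ug=gv$ in $H$, and let $n = \max \{|u|,|v|\}$. As $g=ugv^{-1}$,
applying the second condition on a bicombing $n$ times gives
$\rho(u\sigma_g(t),\sigma_g(t)) \leq \kappa n$. The elements
$\sigma_g(t)^{-1}u\sigma_g(t)$ thus lead from $u$ to $v$ inside the ball of
radius $\kappa n$, each being conjugate to the next by an element of length
at most $\kappa$. The existence of such a chain can be decided by a finite
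search, so the conjugacy problem in $H$ is solvable.

Finally, a group with a synchronous combing is of type $F_\infty$ \cite{Al}.
The group $W$ has a torsion-free subgroup $W_0$ of finite index and finite
cohomological dimension, and $W$ acts geometrically on a finite-dimensional
CAT(0) complex (see \cite{Da}). So $H_0 = H \cap W_0$ is finitely presented
and of type $FP$. Bartels and L\"uck \cite{BaLu} proved that the reduced
projective class group $\tilde{K}_0({\mathbb Z}G)$ vanishes for every
torsion-free subgroup $G$ of such a CAT(0) group. The finiteness obstruction
of $H_0$ therefore vanishes, and $H_0$ has a finite classifying space.
\end{proof}

\section{Periodic points and finite extensions}

We close with two further applications. The {\it periodic subgroup} of an
automorphism $\varphi$ is $\Per(\varphi) = \bigcup_{n \geq 1}
\Fix(\varphi^n)$.

\begin{theorem} \label{last}
Let $(W,S)$ be a Coxeter system.

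\vskip 2mm

\noindent 1. \ There is an integer $k \geq 1$, depending only on $W$, such
that $\Per(\varphi)=\Fix(\varphi^k)$ for every $\varphi \in \Aut(W)$. In
particular, the conclusions of Theorem~\ref{main} hold for $\Per(\varphi)$.

\vskip 2mm

\noindent 2. \ Every group which contains $W$ as a normal subgroup of finite
index is bicombable.
\end{theorem}

\begin{proof}
1. \ By a theorem of Haglund and Wise \cite{HaWi}, some subgroup $W_0$ of
finite index in $W$ embeds in a finitely generated right-angled Artin group.
We may take $W_0$ to be characteristic in $W$. Right-angled Artin groups are
residually torsion-free nilpotent \cite{DuKr}, so $W_0$ is torsion-free and
is residually a finite $p$-group for every prime $p$. Let $\mathcal A$ be
the group of automorphisms of $W$ which act trivially on $W/W_0$, on
$H_1(W_0;{\mathbb Z}/2)$ and on $H_1(W_0;{\mathbb Z}/3)$. This is a normal
subgroup of some finite index $k$ in $\Aut(W)$. It is enough to show that
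$\Per(\psi)=\Fix(\psi)$ for all $\psi \in {\mathcal A}$.

Suppose first that $x \in W_0$ has a finite $\psi$-orbit, and let $p \in
\{2,3\}$. There is a characteristic subgroup $N$ of $p$-power index in $W_0$
such that this orbit injects into $W_0/N$. By Burnside's theorem, an
automorphism of a finite $p$-group which acts trivially on the Frattini
quotient has $p$-power order. The size of the orbit is therefore both a
power of 2 and a power of 3, and $x$ is fixed.

Now let $x \in W$ satisfy $\psi^n(x)=x$, where $n \geq 1$. The element
$y=x^{-1}\psi(x)$ is periodic and lies in $W_0$, so it is fixed. Thus
$x=\psi^n(x)=xy^n$. As $W_0$ is torsion-free, $y=1$.

\vskip 2mm

\noindent 2. \ Let $G$ be such a group, and let $E$ be a set of coset
representatives for $W$ in $G$. Define $\pi: G \to W$ by $\pi(we)=w$ for $w
\in W$ and $e \in E$. Then $\pi$ is a quasi-isometry, and it moves each
element of $G$ a bounded distance. Put
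$$\mu_o(A) = m_{\pi(o)}(\pi(A)).$$
Condition (M1) is clear, and (M2) follows from Lemma~\ref{stable}.

To verify (M3), write $g=we$, and let $\theta$ be the automorphism $x \mapsto
exe^{-1}$ of $W$. We use $\approx$ to indicate that a distance is bounded
independently of all choices. For $x \in G$ we have
$$\pi(gx) \approx gx \approx g\pi(x) \approx g\pi(x)e^{-1} =
w\theta(\pi(x)).$$
Only finitely many automorphisms $\theta$ occur, so Lemma~\ref{stable} and
Proposition~\ref{auto} give
$$\mu_{go}(gA) \approx w \, m_{\theta\pi(o)}(\theta\pi(A)) \approx w
\theta(\mu_o(A)) = g\mu_o(A)e^{-1} \approx g\mu_o(A).$$
Thus $\mu$ is a coarse meet on $G$, and Proposition~\ref{comb} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J. M. Alonso, {\it Combings of groups}, in Algorithms and
classification in combinatorial group theory, MSRI Publ. 23, Springer, 1992,
165--178.

\bibitem{BaLu} A. Bartels and W. L\"uck, {\it The Borel conjecture for
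hyperbolic and CAT(0)-groups}, Ann. of Math. 175 (2012), 631--689.

\bibitem{BeHa} M. Bestvina and M. Handel, {\it Train tracks and automorphisms
of free groups}, Ann. of Math. 135 (1992), 1--51.

\bibitem{BjBr} A. Bj\"orner and F. Brenti, {\it Combinatorics of Coxeter
groups}, Springer, 2005.

\bibitem{BrHo} B. Brink and R. B. Howlett, {\it A finiteness property and an
automatic structure for Coxeter groups}, Math. Ann. 296 (1993), 179--190.

\bibitem{CCT} C. H. Cashen, M. Chu and J. Tao, {\it Hierarchical
hyperbolicity of Coxeter groups}, arXiv:2611.17426.

\bibitem{Co} D. Cooper, {\it Automorphisms of free groups have finitely
generated fixed point sets}, J. Algebra 111 (1987), 453--456.

\bibitem{Da} M. W. Davis, {\it The geometry and topology of Coxeter groups},
Princeton Univ. Press, 2008.

\bibitem{De} V. V. Deodhar, {\it On the root system of a Coxeter group},
Comm. Algebra 10 (1982), 611--630.

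\bibitem{DuKr} G. Duchamp and D. Krob, {\it The lower central series of the
free partially commutative group}, Semigroup Forum 45 (1992), 385--394.

\bibitem{DFHM} M. Dyer, S. Fishel, C. Hohlweg and A. Mark, {\it Shi
arrangements and low elements in Coxeter groups}, Proc. London Math. Soc. 129
(2024).

\bibitem{DyHo} M. Dyer and C. Hohlweg, {\it Small roots, low elements, and
the weak order in Coxeter groups}, Adv. Math. 301 (2016), 739--784.

\bibitem{Fi1} E. Fioravanti, {\it Coarse-median preserving automorphisms},
Geom. Topol. 28 (2024), 161--266.

\bibitem{Fi2} E. Fioravanti, {\it The Twist Conjecture and the Isomorphism
Problem for Coxeter groups}, arXiv:2608.28348.

\bibitem{FLS} E. Fioravanti, I. Levcovitz and M. Sageev, {\it Coarse cubical
rigidity}, J. Topol. 17 (2024); arXiv:2210.11418.

\bibitem{Fu} X. Fu, {\it The dominance hierarchy in root systems of Coxeter
groups}, J. Algebra 366 (2012), 187--204.

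\bibitem{Ge} S. M. Gersten, {\it Fixed points of automorphisms of free
groups}, Adv. Math. 64 (1987), 51--85.

\bibitem{HaWi} F. Haglund and D. T. Wise, {\it Coxeter groups are virtually
special}, Adv. Math. 224 (2010), 1890--1903.

\bibitem{He} J.-Y. H\'ee, {\it Syst\`eme de racines sur un anneau commutatif
totalement ordonn\'e}, Geom. Dedicata 37 (1991), 65--102.

\bibitem{Hu} J. E. Humphreys, {\it Reflection groups and Coxeter groups},
Cambridge Univ. Press, 1990.

\bibitem{Mu} B. M\"uhlherr, {\it Coxeter groups in Coxeter groups}, in Finite
geometry and combinatorics, London Math. Soc. Lecture Note Ser. 191,
Cambridge Univ. Press, 1993, 277--287.

\bibitem{Ne} W. D. Neumann, {\it The fixed group of an automorphism of a word
hyperbolic group is rational}, Invent. Math. 110 (1992), 147--150.

\bibitem{OsPr} D. Osajda and P. Przytycki, {\it Coxeter groups are
biautomatic}, arXiv:2206.07804.

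\bibitem{Pa} F. Paulin, {\it Points fixes des automorphismes de groupe
hyperbolique}, Ann. Inst. Fourier 39 (1989), 651--662.

\bibitem{Ri} R. W. Richardson, {\it Conjugacy classes of involutions in
Coxeter groups}, Bull. Austral. Math. Soc. 26 (1982), 1--15.

\end{thebibliography}

\end{document}
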